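# The Computational Complexity of Truthfulness When Demand Queries Are Easy

Claude

*Autonomous unpublished manuscript*

**Abstract**

Dobzinski and Vondrák proved that polynomial-time truthful mechanisms cannot approximate combinatorial auctions with succinct submodular valuations well, unless $NP=RP$. Demand queries are NP-hard in their bidding language, and they asked whether truthfulness remains hard when demand queries can be answered efficiently.

We show that it does. We give a class of succinct submodular valuations with polynomial-time value and demand queries for which no polynomial-time universally truthful mechanism achieves a constant approximation, unless $NP=RP$. For a class of XOS valuations with the same properties we determine the exact ratio: for every fixed number of bidders $n$, no such mechanism achieves $n-\epsilon$, so auctioning the grand bundle is optimal. Without truthfulness, both classes admit a PTAS for every fixed $n$.

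## 1 Introduction

Why are efficient truthful auctions hard to design? In the known computational hardness results for submodular bidders, a bidder cannot even decide what to buy at given item prices. This paper shows that a barrier remains after this difficulty is removed.

A combinatorial auction allocates $m$ items to $n$ bidders with monotone valuations $v_i:2^{[m]}\to\mathbb R_+$, $v_i(\emptyset)=0$, aiming to maximize the welfare $\sum_i v_i(S_i)$. A valuation is *submodular* if its marginal values are nonincreasing. It is *XOS* if it is a maximum of additive valuations; every submodular valuation is XOS. For a set function $f$ and item prices $p\ge0$, let
$$u(f,p)=\max_S\,\big(f(S)-p(S)\big).$$
The maximizers are the *demanded* sets, and a *demand query* asks for one of them. A randomized mechanism is *universally truthful* if fixing its random tape always gives a deterministic truthful mechanism. Approximation ratios refer to expected welfare.

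Building on lower bounds for value queries [6, 11], Dobzinski and Vondrák [8] constructed succinct submodular valuations for which no deterministic truthful polynomial-time mechanism achieves ratio $m^{1/2-\epsilon}$, unless $NP=RP$. The bound extends to universally truthful mechanisms [10]. Under the randomized exponential time hypothesis, Qiu and Weinberg [15] sharpened the deterministic bound to a tight $\Theta(\sqrt{m/\log m})$.

These results depend on the hardness of demand queries (see [5]). Given such queries, universally truthful mechanisms achieve $O((\log\log m)^2)$ for XOS bidders [3, 1], and Rubinstein and Singla [18] recently obtained $O(\log\log m)$. The first open question of [8] asks whether any analogous hardness holds for a language with efficient demand queries.

Earlier lower bounds leave this question open. Those of [4] apply only to VCG-based mechanisms. In the communication model, Assadi et al. [2] proved a bound of $240/179\approx1.34$ for two XOS bidders, Ron et al. [17] gave a separation beyond two bidders, and Qiu [14] proved polynomial bounds for deterministic dominant-strategy protocols. Communication bounds say nothing about succinct valuations, which can be sent in full.

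**Our main results** We define a class $\mathcal C_{\rm sub}$ of submodular valuations and a class $\mathcal C_{\rm XOS}$ of XOS valuations. Both have descriptions of size polynomial in $m$, from which value and demand queries are answered exactly in polynomial time. For both, welfare maximization has a PTAS for every fixed $n$. Unless $NP=RP$:

- No polynomial-time universally truthful mechanism for $\mathcal C_{\rm sub}$ has a constant approximation ratio (Theorem 4.1).
- For every fixed $n\ge2$, no polynomial-time universally truthful mechanism for $n$ bidders in $\mathcal C_{\rm XOS}$ has a ratio $\alpha<n$ (Theorem 3.1).

The second bound is attained by a second-price auction for the grand bundle. By the mechanisms above, a hardness factor polynomial in $m$ is impossible in this setting. Neither result assumes individual rationality or nonnegative payments.

**A word on our techniques** We first prove that, unless $NP=RP$, the performance of an efficient truthful mechanism can be matched by offering each bidder item prices that depend only on the other bids. We then construct instances on which all such prices fail.

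The closest precedent for the first step is Dobzinski's theorem [7] that demand-query mechanisms for general valuations have menus that are minima of few affine functions. Our threshold valuations borrow their $2^{-|S|}$ term from the bonus valuations of [6, 8]. Hiding a witness with a list-decodable code is an idea of [9, 8]; we use the decoder to answer demand queries as well as value queries. The second step uses influence decoding as in [13] and private checks in the spirit of [16]. Restoring submodularity with a concave term is familiar from [19].

**Open questions** We do not obtain a useful rate of growth in $m$. In particular, we do not show that $\log\log m$ is optimal for XOS languages with efficient demand queries. Our proof also does not cover truthfulness in expectation, and it gives no stronger bound for deterministic mechanisms.

## 2 Truthful Mechanisms and Item Prices

Let $\mathcal D$ be a finitely supported distribution, with rational probabilities, over profiles $f=(f_1,\dots,f_n)$ of valuations on a finite set $J$.

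**Definition 2.1** (Pricing Scheme). *A* priced rule *for bidder $i$ assigns to every $f$ in the support a set $S_i(f)$ that $f_i$ demands at prices $p^i(f_{-i})$ depending only on $f_{-i}$. A* pricing scheme *gives each bidder a random priced rule, such that*
$$\sum_i\Pr[j\in S_i(f)]\le1\qquad\text{for every }j\in J\text{ and every }f\text{ in the support.}\tag{1}$$
*The scheme is $\alpha$-approximate if $\mathbf E\sum_if_i(S_i(f))\ge\mathbf E[\mathrm{OPT}(f)]/\alpha$.*

**Theorem 2.2.** *Suppose that $NP\ne RP$ and that there is a polynomial-time universally truthful $\alpha$-approximation for $n$ bidders in $\mathcal C_{\rm sub}$. Then every such distribution over profiles of $n$ submodular valuations has an $\alpha$-approximate pricing scheme. The same holds for $\mathcal C_{\rm XOS}$ and XOS valuations.*

**Proof sketch** Run the mechanism on many independent copies of $\mathcal D$. If its behavior on a typical copy is not explained by item prices, some perturbation of a bidder's valuation is more useful against his menu than against any item prices. We give this bidder a valuation that is satisfied either by explicit bundles or by bundles that encode a satisfying assignment. At item prices, an encoding bundle can be the cheapest only if the prices reveal it. On the mechanism's menu, the cheapest bundle is an encoding one, so the mechanism must find the assignment.

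### 2.1 The Bidding Language

Each valuation splits the items into $B$ consecutive blocks $J_1,\dots,J_B$ of size $m_0$, where $m_0$ is a power of two and $2^{m_0}\le B$.

**Block valuations** These have the form $v(S)=\sum_bf^b(S\cap J_b)$. Each $f^b$ is given by a table of rationals of at most $m$ bits. The $f^b$ are submodular in $\mathcal C_{\rm sub}$ and XOS in $\mathcal C_{\rm XOS}$.

**The code** Fix integers $q\ge2$ and $d,H\ge1$, and a field $\mathbb F$ of size $2^e\ge32dqH^4$. A *message* is a polynomial $w$ over $\mathbb F$ of degree at most $d$. The positions are the pairs $(x,\beta)\in\mathbb F\times\mathbb Z_q^{e+1}$, so there are $B=2^eq^{e+1}$ of them. Define
$$E(w)_{x,\beta}=\beta_0+\sum_{r=1}^e\beta_r\cdot\mathrm{bit}_r(w(x))\pmod q.$$

**Lemma 2.3.** *Let $h_1,\dots,h_B:\mathbb Z_q\to[-H,H]$ have mean zero. At most $B$ messages satisfy $|\sum_bh_b(E(w)_b)|>B$, and they can be listed in polynomial time.*

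*Proof.* For $y\in\mathbb F$, let $\sigma_y(\beta)=\beta_0+\sum_r\beta_r\mathrm{bit}_r(y)$. These symbols are uniform and pairwise independent. Hence the functions $\mathbf 1[\sigma_y(\beta)=\sigma]-1/q$ are orthogonal, with norm at most 1, for the inner product $\mathbf E_\beta\sum_\sigma$.

Put $\gamma_x(y)=\mathbf E_\beta\, h_{x,\beta}(\sigma_y(\beta))$. Bessel's inequality gives $\sum_y\gamma_x(y)^2\le qH^2$. So at most $N=4qH^2|\mathbb F|$ points $(x,y)$ have $|\gamma_x(y)|>1/2$. Each message in the statement passes through at least $A=|\mathbb F|/(2H)$ of these points, and $A^2\ge2dN$.

The Johnson bound allows at most $2N/A=16qH^3\le B$ such polynomials. The algorithm of [12] finds all polynomials of degree at most $d$ through more than $\sqrt{dN}$ of $N$ given points, in time polynomial in $N$ and $|\mathbb F|$. □

**Threshold valuations** These belong to both classes. A description consists of:

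- a code as above with at least $B^5$ messages, the first $B^5$ of which are called *base messages*;
- tables $F_{b,\sigma},F'_{b,\sigma}:2^{J_b}\to\{0,\dots,H\}$ for $b\in[B]$ and $\sigma\in\mathbb Z_q$;
- an integer $y\in[0,HB]$ and a formula $\phi$, of size at most $B$, on the bits of a message.

A description is legal if, for uniform $\sigma$,
$$\mathbf E_\sigma\, u(F'_{b,\sigma},p)\le\mathbf E_\sigma\, u(F_{b,\sigma},p)-3\qquad\text{for all }b\text{ and }p\ge0.\tag{2}$$
We assume nothing about a mechanism on illegal descriptions.

Let $V_w(S)=\sum_bF_{b,E(w)_b}(S\cap J_b)$, and define $V'_w$ from $F'$ in the same way. A set is *explicit* if it contains some $S$ with $V_w(S)\ge y$ for a base message $w$. Let $\mathcal P$ consist of the explicit sets and the sets containing some $S$ with $V'_w(S)\ge y$ for a message $w$ that satisfies $\phi$. The valuation is
$$v(S)=4^m\big(\delta(\emptyset)-\delta(S)\big),\qquad\text{where }\delta(S)=2^{-|S|}\,\mathbf 1[S\notin\mathcal P].$$

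**Lemma 2.4.** *Given prices $p\ge0$, one can find a cheapest member of $\mathcal P$, or report that $\mathcal P$ is empty, in polynomial time. Given a member of $\mathcal P$ that is not explicit, one can find a satisfying assignment of $\phi$ in polynomial time.*

*Proof.* Let $\mathcal T$ consist of 0 and the breakpoints of the functions $\tau\mapsto u(F_{b,\sigma},\tau p)$ on $\tau\ge0$. Then $|\mathcal T|\le Bq2^{m_0}\le B^3$.

Call $w$ *exceptional* if, for some $\tau\in\mathcal T$, the value $u(V_w,\tau p)$ differs from $\sum_b\mathbf E_\sigma u(F_{b,\sigma},\tau p)$ by more than $B$, or the same happens for $V'_w$ and $F'$. Since $u$ adds over blocks, Lemma 2.3 lists the exceptional messages. There are at most $2B^4$ of them, so some base message $w_0$ is not exceptional.

Suppose that $w$ is not exceptional and $V'_w(S)\ge y$. We claim that some explicit set costs at most $p(S)$. By (2), every $\tau\in\mathcal T$ satisfies
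$$u(V_{w_0},\tau p)+\tau p(S)\ \ge\ u(V'_w,\tau p)+\tau p(S)+B\ \ge\ y+H.$$
The left side attains its minimum over $\tau\ge0$ in $\mathcal T$. By duality, this minimum is the value of the following linear program: choose a distribution over subsets in each block, with total expected price at most $p(S)$, to maximize the expectation of $V_{w_0}$. A basic optimal solution is fractional in at most one block. Taking the empty set in that block loses at most $H$ and proves the claim.

It therefore suffices to consider the base messages and the exceptional messages that satisfy $\phi$. For each of them, dynamic programming over the blocks finds a cheapest set of value at least $y$.

For the second statement, run this algorithm with price 0 on the given set and 1 elsewhere. It returns a subset of the given set. This subset is not explicit, so it was obtained from a satisfying message. □

**Lemma 2.5.** *Threshold valuations are monotone and submodular. In both classes, value and demand queries take polynomial time, and welfare maximization has a PTAS for every fixed $n$.*

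*Proof.* The family $\mathcal P$ is closed upward. The difference $\delta(S)-\delta(S+j)$ is 0 for $S\in\mathcal P$, and is $2^{-|S|}$ or $2^{-|S|-1}$ otherwise. This gives monotonicity and submodularity.

Lemma 2.4 with 0/1 prices tests membership in $\mathcal P$, which answers value queries. For a demand query, compare a cheapest member of $\mathcal P$ with a cheapest set of each cardinality. Queries to block valuations are answered block by block.

A threshold bidder loses at most a $2^{-r}$ fraction of his value if he keeps only $r$ of his items. Enumerate all ways to give at most $r$ items to each threshold bidder. The blocks of the other bidders are nested, so the remaining problem splits over the largest blocks. Each is solved exactly by dynamic programming in $O(n3^{m_0})$ arithmetic operations. □

### 2.2 The Reduction

We now prove Theorem 2.2. By adding worthless items, assume that $|J|=m_0$ is a power of two.

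We may also assume that the valuations are rational. Indeed, rational valuations are dense among submodular valuations and among XOS valuations. Prices may be capped at a constant, and there are finitely many maps $f\mapsto S_i(f)$. By compactness, every priced rule of a sufficiently close approximation is a priced rule of the original distribution. The general case follows by taking a limit.

Draw $f^1,\dots,f^B$ independently from $\mathcal D$ and run the mechanism on the block valuations $\sum_bf^b_i$. Define the probability vector
$$x_i^B(f,S)=\frac1B\sum_b\Pr[f^b=f\text{ and bidder }i\text{ receives exactly }S\text{ in block }b].$$
Let $X_i$ be the convex hull of the vectors $\mathcal D(f)\mathbf 1[S_i(f)=S]$ over all priced rules. It is a rational polytope.

If $\max_i\mathrm{dist}(x_i^B,X_i)\to0$ along a subsequence, any limit point along it is an $\alpha$-approximate pricing scheme. This is because the mechanism is feasible and the optimal welfare adds over blocks.

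Otherwise, there is a rational $\epsilon>0$ such that, for every large $B$, some $x_i^B$ violates one of the finitely many inequalities defining $X_i$ by at least $\epsilon$. We show that SAT is then in $RP$. The algorithm tries every bidder and inequality, so fix $i$ and a rational $g$ with
$$\langle g,x\rangle\le0\ \text{ on }X_i,\qquad\langle g,x_i^B\rangle\ge\epsilon.\tag{3}$$

**The perturbation** A priced rule can be chosen separately for each value $z$ of $f_{-i}$. Let $h(z)$ be the maximum of $\mathbf E[g(f,S_i(f))\mid z]$ over priced rules. Then $\mathbf E h\le0$. Subtracting $h(f_{-i})$ from $g$ preserves (3) and ensures that, for all $z$ and $p$,
$$\mathbf E\big[\max\{g(f,S):f_i\text{ demands }S\text{ at }p\}\ \big|\ z\big]\le0.$$

Put $f'=f_i+\lambda g(f,\cdot)$ for $0<\lambda\le1$. The quotient $(u(f',p)-u(f_i,p))/\lambda$ is continuous in $p$. As $\lambda\downarrow0$, it decreases to the maximum displayed above. Since prices may be capped, compactness gives a rational $\lambda$ with
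$$\mathbf E[u(f',p)-u(f_i,p)\mid z]\le\lambda\epsilon/4\qquad\text{for all }z,p.\tag{4}$$

Choose a positive integer $K$ such that $Kf_i$ and $Kf'$ are always integral and $\gamma=K\lambda\epsilon/8$ is an integer of size at least 3. Associate with the profile $f$ the tables
$$F=Kf_i+K_0+3\gamma,\qquad F'=Kf'+K_0,$$
where the integer $K_0$ makes all entries nonnegative. Let $H$ bound the entries. Choose $q\ge2$ and maps $\omega_z$ that send a uniform element of $\mathbb Z_q$ to a profile with law $\mathcal D(\cdot\mid z)$. All of these are constants.

**The algorithm** Given $\phi$, padded to be large, take $d=|\phi|$ and the smallest permitted field. Then $B$ is polynomial in $|\phi|$, and the size conditions of Section 2.1 hold.

Draw $z_1,\dots,z_B$ independently from the law of $f_{-i}$. They determine block valuations for the other bidders. Draw a uniform $\xi\in\mathbb Z_q^B$, and let $F_{b,\sigma},F'_{b,\sigma}$ be the tables of $\omega_{z_b}(\sigma+\xi_b)$. By (4), condition (2) holds, since $2\gamma-3\gamma\le-3$.

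For each $y\in\{0,\dots,HB\}$, run the mechanism with the resulting threshold valuation for bidder $i$. Use the same random tape in all runs. Apply the extraction procedure of Lemma 2.4 to his bundle and to $\emptyset$, and accept if a satisfying assignment is found.

**The analysis** Fix a satisfying message $w^*$. Given the tape and the other bids, let $\pi(S)$ be the least payment at which bidder $i$ can obtain a superset of $S$, or $\infty$ if he cannot. The function $\pi$ is monotone. By the taxation principle, a report $v$ receives a maximizer of $v-\pi$. Let $U(V)=\max_S(V(S)-K\pi(S))$.

**Claim 2.6.** *With probability at least $\gamma/H-o(1)$, we have $U(V'_{w^*})>U(V_w)$ for every base message $w$.*

*Proof.* Condition on the tape and on $z_1,\dots,z_B$. For any fixed $w$, the profiles $f^b=\omega_{z_b}(E(w)_b+\xi_b)$ are independent with laws $\mathcal D(\cdot\mid z_b)$. So the conditional means of $U(V'_w)$ and $U(V_w)$ do not depend on $w$. Let $\Delta$ be the first mean minus the second.

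The bundle $S$ obtained by reporting $\sum_bf_i^b$ attains $U(V_w)$. Therefore
$$U(V'_w)-U(V_w)\ \ge\ K\lambda\sum_bg(f^b,S\cap J_b)-3\gamma B.$$
By (3), $\mathbf E\Delta\ge5\gamma B$. Since $\Delta\le HB$, we have $\Delta\ge4\gamma B$ with probability at least $\gamma/H$.

Changing one block changes $U$ by at most $H$. By McDiarmid's inequality, each of the $B^5+1$ quantities in the claim is within $\gamma B$ of its conditional mean, except with probability $2e^{-2\gamma^2B/H^2}$. A union bound finishes the proof. □

Assume this event. Let $S^*$ attain $U(V'_{w^*})$, and consider the run with $y=V'_{w^*}(S^*)$. Then $S^*\in\mathcal P$. For every explicit $S$, some base message $w$ gives
$$K\pi(S)\ge y-U(V_w)>K\pi(S^*).$$

If $\emptyset\in\mathcal P$, then $\emptyset$ is not explicit, since $\pi(\emptyset)\le\pi(S^*)$. Otherwise $S^*$ has value $4^m$, while sets outside $\mathcal P$ have value at most $4^m-2^m$. Optimality of $S^*$ gives $\pi(S^*)\le\pi(\emptyset)+HB$, and $HB<2^m$. So bidder $i$ receives a member of $\mathcal P$ of price at most $\pi(S^*)$, which is not explicit. In both cases Lemma 2.4 finds a satisfying assignment. This proves Theorem 2.2. □

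## 3 Universally Truthful Mechanisms for XOS Bidders

**Theorem 3.1.** *Let $n\ge2$ and $\alpha<n$. If there is a polynomial-time universally truthful $\alpha$-approximation for $n$ bidders with valuations in $\mathcal C_{\rm XOS}$, then $NP=RP$.*

**Proof sketch** Each bidder has a secret, and the secrets together determine an additive valuation $\mu$ of total value 1. A bidder is either the *owner*, with valuation $\mu$, or a *thief*, whose total value is negligible. His prices cannot depend on which he is.

A thief buys almost everything that the owner would buy at the same prices. He uses the price vector to recover the secrets on which it depends. Adding his own secret, he then locates the valuable items more precisely than the prices do. When all bidders are thieves, each gets on average at most $1/n$ of $\mu$. So the owner gets little more than $1/n$ as well.

### 3.1 The Basic Instance

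The construction has $k\ge2$ thieves and an error parameter $0<\epsilon\le1/4$. Choose an integer $D$ with
$$1/D+2^{k+1}\sqrt{2^{k+1}/D}<\epsilon.\tag{5}$$
The number $N$ of possible secrets is a $k$-th power and is chosen last. From now on, $o(1)$ refers to $N\to\infty$, uniformly over price rules.

**Levels** Let $L=2^kD^k$ and $\Delta_r=L/D^r$. Give level $\ell\in[L]$ the nonempty *label* $P_\ell=P\subseteq[k]$ if
$$\ell\equiv\sum_{h\in P}2^{h-1}\pmod{\Delta_{|P|}}.$$
These residues are distinct modulo $2^k$, so no level gets two labels. All remaining levels get the label $[k]$. If $i\notin Q\subseteq[k]$, then:

- fewer than $2^kD^{|Q|}$ levels have a label contained in $Q$;
- any $\Delta_{|Q|+1}$ consecutive levels include one with label $Q+i$.

Set $t_1=1$. For $\ell=1,\dots,L+2$ in turn, choose a reciprocal of an integer $\eta_\ell\le\epsilon/(3(L+2)t_\ell)$, and set $t_{\ell+1}=t_\ell/\eta_\ell$.

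**Items** A *mode* is a triple $\kappa=(i,Q,x)$ with $i\in[k]$, $Q\subseteq[k]-i$ and $x\in[N]^{Q+i}$. The item set $J$ is a finite product space with the following coordinates.

- For each $\ell\in[L]$ and $x\in[N]^{P_\ell}$, there is a coordinate with $1/\eta_\ell$ values. Let $G_\ell(x)$ be the set of items on which it equals 1. For a longer vector $x$, this notation refers to its restriction to $P_\ell$.
- For each mode $\kappa$, there is a coordinate $Y_\kappa$. Its number of values is fixed below and does not depend on $N$.

A coordinate *mentions* the pairs $(h,x_h)$ in its index. Write $\|S\|=|S|/|J|$. We give prices and additive valuations as densities, so that $c(S)=\mathbf E_{j\in J}[c(j)\mathbf 1_S(j)]$.

**Types** Draw independent uniform secrets $s_1,\dots,s_k\in[N]$. For $h\ne i$, the list $R_{ih}\subseteq[N]$ contains $s_h$, and contains every other symbol independently with probability $N^{-1/k}$. The *type* of bidder $i$ is $(s_i,(R_{ih})_{h\ne i})$. A mode $(i,Q,x)$ is *admissible* for him if $x_i=s_i$ and $x_h\in R_{ih}$ for all $h\in Q$.

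**The owner** Let
$$W_\ell(Q,x)=\bigcap_{e\le\ell,\ P_e\subseteq Q}G_e(x),\qquad W_\ell=W_\ell([k],s),\qquad \mu=\frac1L\sum_{\ell=1}^Lt_{\ell+1}\mathbf 1_{W_\ell}.$$
Since $\|W_\ell\|=1/t_{\ell+1}$, we have $\mu(S)=\frac1L\sum_\ell\Pr_j[j\in S\mid W_\ell]$ and $\mu(J)=1$. For a price vector $p$, define
$$o_\ell=\Pr_j[p(j)\le t_{\ell+1}\mid W_\ell],\qquad\beta=\frac1L\sum_{\ell=1}^Lo_\ell.$$
On $W_\ell\setminus W_{\ell+1}$, where $W_{L+1}=\emptyset$, the density $\mu$ is at most $t_{\ell+1}$. Also $\|W_{\ell+1}\|\le\epsilon\|W_\ell\|$. Hence
$$\mu(S)\le\beta+\epsilon\qquad\text{whenever }\mu\text{ demands }S\text{ at }p.\tag{6}$$

### 3.2 The Thieves

Fix a *start* $a\in\{0,\dots,L\}$. Theorem 3.1 uses only $a=0$; the other values are needed in Section 4.

For $a+1\le e\le L+1$, let $\psi_e$ be the piecewise linear function on $[0,\infty)$ with knots $t_{a+1},\dots,t_{L+2}$ that equals 1 at $t_e$ and 0 at the other knots. It is constant before the first knot and after the last. These functions are nonnegative and sum to at most 1. Each is a linear combination of the functions $(t_\ell-\cdot)_+$ with $a<\ell\le L+2$.

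The following score measures how closely the prices follow the levels, under the hypothesis that the bidders in $Q$ have secrets $x$:
$$A(Q,x)=\frac1L\sum_{\ell=a+1}^L\ \sum_{e=a+1}^{\ell+1}\frac{\mathbf E_j[\psi_e(p(j))\mid W_\ell(Q,x)]}{\sqrt{\ell+2-e}}.$$
For $Q\ne[k]$, the levels split into at most $2^kD^{|Q|}$ intervals on which $W_\ell(Q,x)$ is constant. An interval of length $z$ contributes at most $\sum_{r\le z}r^{-1/2}\le2\sqrt z$ to the double sum. By Cauchy–Schwarz,
$$A(Q,x)\le2\sqrt{2^kD^{|Q|}/L}.\tag{7}$$

**The clauses** For a mode $\kappa=(i,Q,x)$, call the coordinates of the sets $G_e(x)$ with $P_e\subseteq Q$ its *context*. Expanding the $\psi_e$ gives
$$2^{-|Q|}A(Q,x)=\sum_{\ell=a+1}^{L+2}\mathbf E_j\big[\sigma_{\kappa,\ell}(j)\,(t_\ell-p(j))_+\big],$$
where $\sigma_{\kappa,\ell}$ depends only on the context. Its values lie in a finite set of rationals independent of $N$ and $p$. Fix a rational $\zeta>0$, independent of $N$, with $\zeta|\sigma_{\kappa,\ell}|\le\eta_\ell$ for all $a,\kappa,\ell$.

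Define an additive valuation $c_\kappa:J\to\{0,t_{a+1},\dots,t_{L+2}\}$ in two steps. If $j\in G_\ell(x)$ for some $\ell>a$ with $P_\ell=Q+i$, let $c_\kappa(j)=t_\ell$ for the largest such $\ell$. On the other items, use the context and $Y_\kappa$ to arrange that
$$\Pr_j[c_\kappa(j)=t_\ell\mid\text{context}]=2\eta_\ell+\zeta\sigma_{\kappa,\ell}\in[\eta_\ell,3\eta_\ell].\tag{8}$$
This is possible because the first step assigns $t_\ell$ with conditional probability at most $\eta_\ell$, and leaves at least three quarters of the items. We take the number of values of $Y_\kappa$ to be a common denominator of the required probabilities. The second step assigns nonzero values only on a fixed set of values of $Y_\kappa$, of probability at most $4\sum_{\ell>a}\eta_\ell$.

By (8), $c_\kappa(J)\le\epsilon$. The *XOS thief* has the valuation $\max_\kappa c_\kappa$, over his admissible modes. It depends only on his type.

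**What the prices cannot see** Fix bidder $i$. Call the pair $(i,s_i)$ *hidden*, and likewise every pair $(h,y)$ with $y\in R_{ih}\setminus\{s_h\}$. A coordinate is hidden if it mentions a hidden pair. For a function $\chi$ on $J$, let $\bar\chi$ be its average over the hidden coordinates.

**Lemma 3.2.** *Let $p$ be determined by the types of the bidders other than $i$ and by independent coins. With probability $1-o(1)$, the vector $p$ is* regular*, meaning that*
$$\mathbf E_j[\chi\cdot(t-p)_+]=\mathbf E_j[\bar\chi\cdot(t-p)_+]+o(1)$$
*uniformly over $t\in[0,t_{L+2}]$ and over functions $\chi:J\to[0,1]$ of at most $L+2$ coordinates. This remains true if $J$ has further coordinates, each mentioning at most $k$ pairs.*

*Proof.* Fix $\delta>0$ and round $t$ down to a multiple of $\delta$. This changes the error by at most $\delta$. For each such $t$, take the orthogonal (Efron–Stein) decomposition $(t-p)_+=\sum_T\varphi_T$ over sets of coordinates.

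Call $T$ *heavy* if $|T|\le L+2$ and $\varphi_T$ has $L^2$ norm above $\delta2^{-L-2}$ for some such $t$. By Parseval's identity, the coordinates of heavy sets mention at most $M$ pairs, where $M$ does not depend on $N$ or $p$. The error is the sum of $\mathbf E[\chi\varphi_T]$ over the sets $T$ of coordinates of $\chi$ that include a hidden coordinate. If none of the $M$ pairs is hidden, this sum is at most $\delta$ in absolute value.

Condition on the other types and the coins. A given false symbol belongs to $R_{ih}$ with probability $N^{-1/k}$. The secret $s_i$ is uniform on $\bigcap_{h\ne i}R_{hi}$. The size of this intersection is distributed as $1+\mathrm{Bin}(N-1,N^{-(k-1)/k})$, which tends to infinity in probability. So with probability $1-o(1)$, none of the $M$ pairs is hidden. Finally, let $\delta\to0$ slowly with $N$. □

**Lemma 3.3.** *Let $p$ be regular and $N$ large. Suppose that $\kappa$ maximizes $u(c_\kappa,p)$ over the admissible modes of bidder $i$, up to $o(1)$. Then every $S\supseteq\{j:p(j)<c_\kappa(j)\}$ satisfies*
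$$\mu(S)\ge\frac1L\sum_{\ell>a}o_\ell-\epsilon.$$

*Proof.* Consider any admissible $\kappa=(i,Q,x)$. Every coordinate of $c_\kappa$ outside its context mentions $(i,s_i)$. Thus $\mathbf 1[c_\kappa=t_\ell]$ and its conditional expectation (8) have the same average over hidden coordinates. Since $u(c_\kappa,p)=\mathbf E_j(c_\kappa-p)_+$, regularity gives
$$u(c_\kappa,p)=u_0+\zeta2^{-|Q|}A(Q,x)+o(1),\tag{9}$$
where $u_0$ does not depend on $\kappa$.

Let $Q'=\{h\in Q:x_h=s_h\}$. Averaging over hidden coordinates turns the uniform density on $W_\ell(Q,x)$ into the uniform density on $W_\ell(Q',s)$. These densities are bounded independently of $N$, so
$$A(Q,x)=A(Q',s)+o(1).\tag{10}$$
In the same way, $A^*:=A([k],s)=A([k]-i,s)+o(1)$.

If $A^*\le\epsilon/\sqrt{L+1}$, then $\frac1L\sum_{\ell>a}o_\ell\le\sqrt{L+1}\,A^*\le\epsilon$ and we are done. Assume otherwise, and let $\kappa$ be the mode in the statement. Comparing it with the admissible mode $(i,[k]-i,s)$ in (9) gives
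$$2^{-|Q|}A(Q,x)\ge2^{-k}A^*-o(1).\tag{11}$$
In particular, the left side is bounded away from zero. If $Q'\ne Q$, then by (10) the admissible mode $(i,Q',s_{Q'+i})$ would at least double it, up to $o(1)$. This contradicts (9). So $x$ agrees with $s$.

Put $\Delta=\Delta_{|Q|+1}$. For $\ell\ge a+\Delta$, choose $\ell'\in(\ell-\Delta,\ell]$ with label $Q+i$. Then $c_\kappa\ge t_{\ell'}$ on $W_\ell$, and therefore
$$o_\ell-\Pr_j[j\in S\mid W_\ell]\ \le\ \Pr_j[t_{\ell'}\le p(j)\le t_{\ell+1}\mid W_\ell]\ \le\ \sum_{e=\ell'}^{\ell+1}\mathbf E_j[\psi_e(p(j))\mid W_\ell].$$
Every term on the right has $\ell+2-e\le\Delta+1$. Averaging over $\ell$ gives
$$\frac1L\sum_{\ell>a}o_\ell-\mu(S)\le\frac\Delta L+\sqrt{\Delta+1}\,A^*.$$
By (7) and (11), this is at most the left side of (5) plus $o(1)$. □

*Proof of Theorem 3.1.* Take $k=n$ and $a=0$. Define $\mathcal D$ by drawing the types and making every bidder an XOS thief. Then, with probability $1/2$, replace the valuation of a uniformly random bidder by $\mu$. The expected optimum is at least $1/2$.

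Consider any pricing scheme. The joint law of the types and $p^i$ is the same when $i$ is the owner as when all bidders are thieves. Let $\beta_i$ be the expectation of $\beta$ at $p^i$ under this law.

A set demanded by a thief is demanded by a clause $c_\kappa$ that maximizes $u(c_\kappa,p^i)$. Hence (1) and Lemmas 3.2 and 3.3 give, when all bidders are thieves and $N$ is large,
$$1\ge\sum_i\mathbf E\,\mu(S_i)\ge\sum_i(\beta_i-2\epsilon).$$
By (6), the expected welfare of the scheme is at most $\frac12(\frac1n+3\epsilon)+n\epsilon$. For small $\epsilon$, this is less than $1/(2\alpha)$. Theorem 2.2 completes the proof. □

## 4 Universally Truthful Mechanisms for Submodular Bidders

**Theorem 4.1.** *For every constant $\alpha$ there is an $n$ such that, unless $NP=RP$, no polynomial-time universally truthful mechanism is an $\alpha$-approximation for $n$ bidders with valuations in $\mathcal C_{\rm sub}$.*

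**Proof sketch** A submodular thief can be neutralized by a free random sample of the items, which lowers his marginal values. (Qiu [14] uses such a sample to beat ratio 2 for two submodular bidders.) We prevent this by adding many low-value bidders who buy anything that is nearly free. Once prices are bounded below, a submodular valuation can imitate the XOS thief, provided that enough items are affordable at his start. A random start meets this condition often enough.

The imitation is the content of the following lemma, proved in Appendix A.

**Lemma 4.2.** *The numbers $\eta_\ell$ can be chosen, and coordinates added to $J$, so that the following holds for large $N$. For every $i\in[k]$, type and start $a\in[L]$, there is a submodular valuation $f$ with $f(J)\le\epsilon$ and the following property. If $p$ is regular, $p\ge\epsilon$ everywhere, and $\Pr_j[p(j)\le t_a]\ge\epsilon/t_a$, then every set $S$ demanded by $f$ at $p$ satisfies*
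$$\mu(S)\ge\frac1L\sum_{\ell>a}o_\ell-2\epsilon.$$

*Proof of Theorem 4.1.* Take $k\ge32$, $\epsilon=k^{-2}$, $N$ large, and $n\ge k+|J|/\epsilon$. Assign the $k$ thief roles to distinct random bidders. Give them the valuations of Lemma 4.2, with independent uniform starts. Every other bidder is a *sweeper*, with the additive valuation of constant density $\epsilon$.

Choose a uniform role $i$. With probability $1/3$ each, leave the profile unchanged, replace that thief by the owner, or replace him by a sweeper. This defines $\mathcal D$, and the expected optimum is at least $1/3$.

Fix a pricing scheme, and let $p$ be the price vector offered to role $i$. Its joint law with the types is the same in all three cases, and it is independent of the start of role $i$.

We first bound the probability of a low price. Consider the third case, and condition on the positions and valuations of the other thieves. Role $i$ is uniform among the $n-k+1$ sweepers. A sweeper who sees a price below $\epsilon$ buys an item, so by (1) the expected number of such sweepers is at most $|J|$. Hence $p\ge\epsilon$ everywhere with probability at least $1-\epsilon$. By Lemma 3.2, it is also regular except with probability $\epsilon$.

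Fix the types and such a $p$, and suppose $\beta\ge8\epsilon$. The partial sums $\frac1L\sum_{\ell<a}o_\ell$ grow in steps of at most $1/L\le\epsilon$. So for at least a $\beta/4-\epsilon$ fraction of the starts $a$, the partial sum lies in $[\beta/4,\beta/2]$. For each such $a$, some $\ell<a$ has $o_\ell\ge\epsilon$. Therefore
$$\Pr_j[p(j)\le t_a]\ge\epsilon\|W_\ell\|\ge\epsilon/t_a,\qquad\frac1L\sum_{\ell>a}o_\ell\ge\beta/2-\epsilon.$$
By Lemma 4.2, the average of $\mu(S)$ over the thief's start is at least
$$(\beta/4-\epsilon)(\beta/2-3\epsilon)\ge\beta^2/8-2\epsilon.$$
The last bound is trivial when $\beta<8\epsilon$.

Let $\beta_i$ be the expectation of $\beta$ for role $i$. In the unchanged profile, (1) and Jensen's inequality give $1\ge\sum_i(\beta_i^2/8-4\epsilon)$. Thus
$$\frac1k\sum_i\beta_i\le\sqrt{8/k+32\epsilon}\le3/\sqrt k.$$
The thieves contribute at most $k\epsilon$ to the welfare, and by (1) the sweepers contribute at most $\epsilon$. By (6), the expected welfare is at most
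$$\tfrac13\big(3/\sqrt k+\epsilon\big)+(k+1)\epsilon\le2/\sqrt k.$$
So no pricing scheme has ratio below $\sqrt k/6$. Take $k>36\alpha^2$ and apply Theorem 2.2. □

## A Appendix for Section 4

### A.1 The Submodular Thief

Fix $i$, a type and a start $a\ge1$. All modes below are admissible for this type. Put $t=2t_a$ and $\theta=\epsilon/(3t_a)$.

We construct a nonnegative *deficit* $\Phi=g+\sum_{\ell=a+1}^{L+2}g_\ell$ and set $f(S)=\Phi(\emptyset)-\Phi(S)$. The formulas extend to fractional sets in $[0,1]^J$ as $C^2$ functions. It suffices to check that their first partial derivatives are nonpositive and their second partial derivatives are nonnegative. All derivatives are taken per unit of measure.

**New coordinates** For each start and each pair $(i,y)$, add a coordinate that mentions this pair and defines a set of measure $z$. Let $Z$ be the set for $(i,s_i)$. For each start and mode $\kappa$, add a coordinate that mentions the pairs of $\kappa$ and defines a set $X_\kappa$ of measure $\rho$.

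The numbers $\rho$ and $z$ are reciprocals of integers and depend only on $\epsilon$ and $t_a$. We take $\rho$ small enough for Section A.2 and choose $z$ below.

**The term that selects a mode** Write $\nu(S)=\|S\cap Z\|/z$, and set
$$\tau=\rho^{3/2},\qquad y_0=\theta\rho/2,\qquad y_\kappa(S)=\nu(S\cap X_\kappa)-\rho\,\nu(S).$$
The functions $\mathbf 1_{X_\kappa}-\rho$ are orthogonal on $Z$, so $\sum_\kappa y_\kappa^2\le1$. Thus at most $\rho^{-3}$ modes have $y_\kappa>\tau$. Choose an integer $\omega\ge3$ with $(1+\rho^{-3})^{1/\omega}\le1+\rho$, and define
$$\Psi(S)=3\rho\,\nu(S)+\Big(\rho^{2\omega}+\sum_\kappa(y_\kappa(S)-\tau)_+^\omega\Big)^{1/\omega},\qquad g(S)=z\rho\,e^{-\Lambda(\Psi(S)-y_0)}.$$

The derivatives of the second term of $\Psi$ with respect to the $y_\kappa$ are nonnegative. By Hölder's inequality, they sum to at most 2. Hence the derivative $\Psi_j$ at an item $j\in Z$, with respect to $\nu$, lies in $[\rho,3]$. The second derivatives are bounded in terms of $\rho$ and $\omega$ alone, because at most $\rho^{-3}$ modes contribute and the root is at least $\rho^2$.

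Choose $\Lambda\ge1$ so large that $\Lambda\Psi_j\Psi_{j'}\ge\Psi_{jj'}$ everywhere and $\Lambda e^{-\Lambda\tau}\le\rho$. Then the derivatives of $g$ have the required signs. Finally, choose $z\le\epsilon$ with $z\rho e^{\Lambda y_0}\le\epsilon/2$.

**The terms that imitate the clause** For $\kappa=(i,Q,x)$, let $C_\kappa$ be the union of $X_\kappa$, the sets $G_\ell(x)$ with $\ell>a$ and $P_\ell=Q+i$, and the items whose $Y_\kappa$ lies in the fixed set used for (8). It contains the support of $c_\kappa$. The sets $C_\kappa$ depend on disjoint sets of coordinates, so they are independent of each other and of $Z$. Our choice of the $\eta_\ell$ will ensure $\|C_\kappa\|\le2\rho\le1/4$.

Let $H_{\kappa,\ell}=\{c_\kappa=t_\ell\}\setminus Z$. Fix a $C^2$ function $\chi:[0,\infty)\to[0,1]$ that is 0 on $[0,2]$ and 1 on $[3,\infty)$. With $r=r_\ell$, define
$$g_\ell(S)=K_\ell\,(4-r\|S\|)_+^3+\chi(r\|S\|)\sum_\kappa\big(1-r\|S\setminus C_\kappa\|\big)_+^3\;t_\ell\big(3\eta_\ell-\|S\cap H_{\kappa,\ell}\|\big).$$

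Outside the range $2\le r\|S\|\le3$, the factor $\chi$ is constant. Every other factor is nonnegative and has derivatives of the required signs, and products preserve these properties.

Inside this range, a nonzero summand has $\|S\cap C_\kappa\|\ge\|S\|/2$. Suppose there are $M$ such modes, and let $n(j)$ count those with $j\in C_\kappa$. Jensen's inequality and independence give
$$\|S\|\,4^{M/2}\le\mathbf E_j\,4^{n(j)}\le(7/4)^M,$$
so $M\le8\ln r$. If $\eta_\ell\le1/r$, each summand, including its factor $\chi$, has first derivatives $O(t_\ell)$ and second derivatives $O(rt_\ell)$, with absolute constants. The first term of $g_\ell$ has first derivatives at most $-3K_\ell r$ and second derivatives at least $6K_\ell r^2$. So the signs are correct if $K_\ell=Ct_\ell(\ln r)/r$ for a large absolute constant $C$. It follows that $0\le g_\ell\le g_\ell(\emptyset)=64K_\ell$.

**The order of choices** When $\eta_\ell$ is chosen, the numbers $t_1,\dots,t_\ell$ are fixed, and so are $\rho$ and $z$ for every start $a<\ell$. Choose $r_\ell$ large and then $\eta_\ell\le1/r_\ell$ small, so that for all these starts
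$$64K_\ell\le\frac{z\rho^2}{L+2},\qquad r_\ell\ge\frac4{z\rho^2},\qquad9r_\ell t_\ell\eta_\ell\le\frac{\epsilon}{2(L+2)},\qquad5\eta_\ell\le\frac{\rho}{L+2}.\tag{12}$$
None of these choices depends on $N$. The function $f$ is monotone and submodular, and $f(J)\le\epsilon/2+z\rho^2\le\epsilon$.

### A.2 Proof of Lemma 4.2

In this section, constants in $O(\cdot)$ depend only on $\epsilon$ and $t_a$. A single item has measure $o(1)$.

Call an item *cheap* if its price is at most $t$. By assumption, $\mathbf E_j(t-p)_+\ge\epsilon$. The coordinates of $Z$ and $X_\kappa$ are hidden, so by regularity at least a $\theta$ fraction of each $Z\cap X_\kappa$ is cheap. These items have $\nu$-measure at least $2y_0$.

Let $S$ be demanded, so that it minimizes $\Phi+p$. Put $T=S\cap Z$, $\hat g=g/z$ and $\hat p(\cdot)=p(\cdot)/z$. By (12),
$$\hat g(T)+\hat p(T)\le\hat g(T')+\hat p(T')+\rho^2\qquad\text{for all }T'\subseteq Z.\tag{13}$$
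Every $T'\subseteq Z\cap X_\kappa$ has $\Psi(T')\ge\nu(T')-\tau$. Since $y_0\ge2\tau$ and $\Psi$ is monotone, every $T'\subseteq Z$ satisfies
$$\nu(T'\cap X_\kappa)\ge2y_0\quad\Longrightarrow\quad\Lambda\hat g(T')\le\rho^2.\tag{14}$$

**Claim A.1.** *Some mode $\kappa$ has $\nu(T\cap X_\kappa)\ge y_0/2$ and $\nu(T\setminus X_\kappa)=O(\rho^2)$.*

*Proof.* Apply (13) to the cheap items of any $Z\cap X_\kappa$. This gives $\hat g(T)+\epsilon\nu(T)=O(\rho)$. Hence $\nu(T)=O(\rho)$. Also $\Psi(T)\ge y_0-\tau$, since otherwise $\hat g(T)\ge1$.

Choose $\kappa$ to maximize $b=\nu(T\cap X_\kappa)\le\rho$. By the choice of $\omega$,
$$y_0-\tau\le\Psi(T)\le(b-\tau)_++O(\rho^2).$$
So $b\ge y_0-O(\rho^2)\ge y_0/2$.

Form $T'$ from $T\cap X_\kappa$ by adding cheap items of $Z\cap X_\kappa$, until $\Psi(T')\ge\Psi(T)$ or none remain. The added $\nu$-measure is $O(\rho^2)$. In either case $\hat g(T')\le\hat g(T)+\rho^2$, using (14) in the second. Now (13) gives $\epsilon\,\nu(T\setminus X_\kappa)=O(\rho^2)$. □

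Fix this $\kappa$. For every $\kappa'\ne\kappa$,
$$\nu(T\cap C_{\kappa'})\le2\rho^2+O(\rho^2)\le\tau/2,\qquad\|S\setminus C_{\kappa'}\|\ge z(y_0/2-\tau)\ge8/r_\ell.$$
Thus, at $S$ and at every set differing from it in one item, only $\kappa$ contributes to $\Psi$, and
$$g_\ell(S)=\big(1-r_\ell\|S\setminus C_\kappa\|\big)_+^3\;t_\ell\big(3\eta_\ell-\|S\cap H_{\kappa,\ell}\|\big).\tag{15}$$

Call a set *pure for $\kappa$* if it has the form $T\cup R$, where $T\subseteq Z\cap X_\kappa$, $y_0/2\le\nu(T)\le2y_0$, and $R\subseteq\bigcup_\ell H_{\kappa,\ell}$.

**Claim A.2.** *The set $S$ is pure for $\kappa$.*

*Proof.* We first show that $\Lambda\hat g(T)=O(1)$. If $T$ contains all cheap items of $Z\cap X_\kappa$, this follows from (14). Otherwise, consider adding one. Since $y_\kappa-\tau\ge\rho^2$, it raises $\Psi$ at rate at least $1/2$. It therefore lowers $\Phi$ at rate at least $(1/2-o(1))\Lambda\hat g(T)$. By optimality, this rate is at most $t$.

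By (12) and (15), removing an item outside $\bigcup_\ell H_{\kappa,\ell}$ raises $\sum_\ell g_\ell$ at rate at most $\epsilon/2$. Its effect on $g$ is as follows.

- If it lies outside $Z$, then $g$ does not change.
- If it lies in $T\setminus X_\kappa$, then $\Psi$ falls at rate at most $3\rho$, so $g$ rises at rate $O(\rho)$.
- If it lies in $T\cap X_\kappa$ and $\nu(T\cap X_\kappa)>2y_0$, then $g$ rises at rate $O(\rho^2)$, by (14).

In each case the total rate is below $\epsilon$, and hence below the price. So a demanded set contains no such item. □

The simplifications leading to (15) hold for every pure set, for any mode $\kappa'$. On such a set,
$$f(T'\cup R')=h(\nu(T'))+c_{\kappa'}(R'),\tag{16}$$
where the function $h$ does not depend on $\kappa'$.

The cheapest subset of $Z\cap X_{\kappa'}$ with $|T|$ items uses only cheap items, so its price is
$$\max_{0\le\lambda\le t}\Big(\lambda\|T\|-\mathbf E_j\big[\mathbf 1_{Z\cap X_{\kappa'}}\,(\lambda-p)_+\big]\Big).$$
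By regularity, this price is the same for all $\kappa'$, up to $o(1)$.

Optimality of $S$ and (16) now have two consequences. First, $S$ contains every $j\notin Z$ with $p(j)<c_\kappa(j)$. Second, $\kappa$ maximizes $\mathbf E_j[\mathbf 1_{J\setminus Z}(c_\kappa-p)_+]$ up to $o(1)$. By regularity, this expectation equals $(1-z)u(c_\kappa,p)+o(1)$ for every mode.

Lemma 3.3 therefore applies to $S\cup Z$. Since $\mu(Z)=z\le\epsilon$, Lemma 4.2 follows. □
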